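\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Stwo}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The axial--radial transition]{Minimizers of the Dirichlet energy with a normal boundary penalization: the axial--radial transition in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all global minimizers of the Dirichlet energy of $\Stwo$-valued maps on the three-dimensional ball, with a boundary penalization of arbitrary strength $w>0$ that favors the normal direction. This is the one-constant Oseen--Frank energy of a nematic droplet with weak homeotropic anchoring. There is a single threshold $w_*\in(3,7)$. Below it, the minimizer is smooth, axially symmetric and unique up to rotations. Above it, the only minimizers are the hedgehogs $\pm x/|x|$. At $w_*$ the two states coexist and there is no other minimizer. As a consequence, we obtain a sharp form of the Brezis--Coron--Lieb inequality in which no boundary values are prescribed. The proof uses the rotated copies of the axial state to build a calibration, which applies to every competitor of finite energy.
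\end{abstract}

\maketitle

\section{Introduction}

In a droplet of nematic liquid crystal, elasticity favors a uniform director, while the surrounding medium often favors a director normal to the interface. The elastic energy scales like the radius and the surface energy like its square. Small droplets are therefore expected to be free of defects, and large ones to carry a radial point defect. This picture goes back to Dubois-Violette and Parodi \cite{DVP}, and a transition between an \emph{axial} and a \emph{radial} configuration was observed by Erdmann, \v{Z}umer and Doane \cite{EZD}. Simulations of ferromagnetic nanoparticles with normal surface anisotropy show a similar competition, between a ``throttled'' state and a hedgehog \cite{Labaye}.

Two neighboring problems are well understood. If the boundary value $x$ is imposed on the unit sphere, then $x/|x|$ is the unique minimizer of the Dirichlet energy. This is the theorem of Brezis, Coron and Lieb \cite{BCL}; see \cite{Lin} for a proof by a null Lagrangian and \cite{BL} for a quantitative version. If the boundary condition is only penalized, but the preferred axis is the same at all boundary points, then Di Fratta, Monteil and Slastikov \cite{DMS} prove uniqueness up to symmetries, and radial symmetry in a ball, for every strength of the penalization. They reflect the components of a minimizer so as to confine it to a convex part of the sphere. Neither method covers the droplet: the first needs the boundary values, and the reflections of the second do not preserve a penalization whose axis is the normal.

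Axial symmetry of minimizers on a three-dimensional ball has proved difficult in related models too. For tangential anchoring, Bronsard, Colinet and Stantejsky \cite{BCS} obtain it under additional hypotheses on the minimizer. For unit $Q$-tensors with radial Dirichlet data, where all minimizers are smooth, Di Fratta, Slastikov and Zarnescu \cite{DSZ} have recently given a computer-assisted proof. For weak anchoring there is a regularity theory \cite{CLR}, but we know of no earlier identification of the minimizers in the droplet. This paper identifies them for every anchoring strength.

\subsection{The model}
Let $B$ be the unit ball of $\RR^3$. For $w>0$ and $\m\in H^1(B,\Stwo)$, set
\begin{equation}\label{energy}
\E_w(\m)=\int_B|\nabla\m|^2+w\int_{\partial B}|\m\times x|^2 .
\end{equation}
The boundary term is the Rapini--Papoular energy \cite{RP}, and $w$ is the radius of the droplet in units of the extrapolation length. Compared with the energy of \cite{DMS}, the fixed axis $e_3$ is replaced by the normal and there is no bulk anisotropy. Smooth critical points solve
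\begin{equation}\label{EL}
-\Delta\m=|\nabla\m|^2\m\ \text{ in }B,\qquad
\partial_r\m=w\,(\m\cdot x)\bigl(x-(\m\cdot x)\m\bigr)\ \text{ on }\partial B .
\end{equation}
The energy is invariant under $\m\mapsto-\m$ and under $\m\mapsto R\,\m(R^{-1}\cdot)$, $R\in SO(3)$. The \emph{hedgehogs} $\pm\hat x$, where $\hat x=x/|x|$, have energy $8\pi$. Constant maps have energy $8\pi w/3$.

We denote by $(\rho,\psi,z)$ the cylindrical coordinates, by $r=|x|$ the radius and by $\theta$ the polar angle. A smooth axially symmetric map
\begin{equation}\label{axial}
u=\sin\vp(\rho,z)\,e_\rho+\cos\vp(\rho,z)\,e_3
\end{equation}
solves \eqref{EL} if
\begin{equation}\label{ELphi}
\Delta\vp=\frac{\sin\vp\cos\vp}{\rho^2}\ \text{ in }B,\qquad
\partial_r\vp=w\sin(\theta-\vp)\cos(\theta-\vp)\ \text{ on }\partial B .
\end{equation}
For $a\in\Stwo$, the copy of $u$ with axis $a$ is $u_a(x)=R\,u(R^{-1}x)$, where $R$ is any rotation with $Re_3=a$.

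\subsection{Contributions of the present work}
The first result constructs the axial state.

\begin{theorem}\label{thm:axial}
There is a continuous family of solutions $\vp^w$ of \eqref{ELphi}, $0<w\leqslant7$, which tends to $0$ as $w\to0$ and has the following properties.
\begin{enumerate}[i)]
\item The function $\vp^w$ is odd in $z$, and $0<\vp^w<\theta$ for $\rho,z>0$. The corresponding map $u^w$ in \eqref{axial} belongs to $C^\infty(\overline B,\Stwo)$.
\item For every $x\in\overline B$, the map $a\mapsto u^w_a(x)$ is a diffeomorphism of $\Stwo$.
\end{enumerate}
\end{theorem}

The main result is the complete phase diagram. It assumes nothing about the symmetry, the degree or the singularities of the competitors.

\begin{theorem}\label{thm:main}
There is $w_*\in(3,7)$ such that the global minimizers of $\E_w$ in $H^1(B,\Stwo)$ are exactly
\begin{enumerate}[i)]
\item the axial states $u^w_a$, $a\in\Stwo$, if $0<w<w_*$;
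\item the axial states $u^w_a$, $a\in\Stwo$, and the hedgehogs $\pm\hat x$, if $w=w_*$;
\item the hedgehogs $\pm\hat x$, if $w>w_*$.
\end{enumerate}
The threshold $w_*$ is the smallest $w$ for which $\E_w(u^w)=8\pi$.
\end{theorem}

The transition is thus of first order. The defect appears at once at the center, and no minimizer is twisted or has an off-center defect. The last result gives two inequalities that come with the classification.

\begin{theorem}\label{thm:ineq}
The following assertions hold.
\begin{enumerate}[i)]
\item Every $\m\in H^1(B,\Stwo)$ satisfies
\begin{equation}\label{sharp}
\int_B|\nabla\m|^2+w_*\int_{\partial B}|\m\times x|^2\geqslant8\pi ,
\end{equation}
and $w_*$ cannot be replaced by a smaller constant.
\item For every $w\in(0,w_*)$ there is $C_w$ such that every $\m\in H^1(B,\Stwo)$ satisfies
\[
\min_{a\in\Stwo}\|\m-u^w_a\|_{H^1(B)}^2\leqslant C_w\bigl(\E_w(\m)-\min\E_w\bigr).
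\]
\end{enumerate}
\end{theorem}

For maps equal to $x$ on $\partial B$, inequality \eqref{sharp} and its equality cases reduce to the theorem of \cite{BCL}, which is not used in the proof. Since $H^1$ line fields on a ball are orientable \cite{BZ}, all three theorems carry over to $\RR P^2$-valued maps.

The method is as follows. By Theorem~\ref{thm:axial}, any competitor can be written as $\m(x)=u^w_{a(x)}(x)$, that is, as an axial state with a variable axis. Its excess energy is a weighted Dirichlet integral of $a$ plus a weighted Jacobian of $a$. The second weight is determined only up to a gradient. We choose this gradient so that the Dirichlet term dominates pointwise, and show that this is possible exactly when $\E_w(u^w)\leqslant8\pi$.

Calibrating by a field of extremals is a classical idea \cite{Weyl}, and the control of the Jacobian by the Dirichlet density is taken from \cite{BCL}. Calibrations and pointwise identities built on a non-explicit symmetric profile have recently been used for planar skyrmions \cite{Duan,Li}; see also \cite{DMSS} for that problem. In our setting the profile solves a partial differential equation, and at $w_*$ the calibration must be exact on both a smooth and a singular map.

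\subsection{Outline}
Section~\ref{sec:axial} proves pointwise bounds for solutions of \eqref{ELphi} and deduces Theorem~\ref{thm:axial}. Section~\ref{sec:identity} contains the formula for the excess energy. The calibration is constructed in Section~\ref{sec:calibration}. Theorems~\ref{thm:main} and~\ref{thm:ineq} are proved in Section~\ref{sec:proof}.

\section{The axial state: Proof of Theorem~\ref{thm:axial}}\label{sec:axial}

\subsection{Profiles and their invariants}
A function of $(\rho,z)$ is called \emph{regular} if it is smooth on the closed unit disk and even in each variable. A \emph{profile} is a solution $\vp=\rho z\tau$ of \eqref{ELphi} such that $\tau$ is regular and positive, $|\vp|<\pi/2$, and the regular function
\[
S=\cos\vp-\frac z\rho\sin\vp
\]
is positive. We fix a profile and work in the quadrant $\rho,z\geqslant0$. On the coordinate axes, identities are understood by continuity. We write $\dot f=r\partial_rf$ and $f'=\partial_\theta f$.

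Let $n=\cos\vp\,e_\rho-\sin\vp\,e_3$. Gradients are written in the frame $(u,n)$ of the meridian plane. The angle between $u$ and $x$ is $\alpha=\theta-\vp$. We set
\begin{gather*}
s=\sin\alpha,\qquad t=\cos\alpha,\qquad \xi=x\cdot u=rt,\qquad \eta=x\cdot n=rs=\rho S,\\
\sigma=\frac{\sin\vp}{\rho},\qquad \beta=\frac{\sin\vp}{z},\qquad c=\frac{\cos\vp}{\rho},\qquad \nabla\vp=(b,N),
\end{gather*}
so that $|\nabla u|^2=b^2+N^2+\sigma^2$. The functions $\xi/z$, $\eta/\rho$, $\sigma/z$ and $\beta/\rho$ are regular and positive. We shall also use the regular functions
\begin{gather*}
\kappa=\frac{\tan\alpha}{\tan\theta}\in(0,1],\qquad \eps=1-\kappa,\qquad X=\frac\eps\kappa,\qquad \Sigma=X+\eps,\qquad \Gamma=X-\eps=X\eps,\\
p=\sigma\xi,\qquad q=\beta\eta,\qquad \ell=1-p,\qquad L=\ell+q .
\end{gather*}
Elementary trigonometry gives
\begin{equation}\label{trig}
\begin{gathered}
r\sigma=\eps t,\quad r\beta=Xs,\quad p=\eps t^2,\quad q=Xs^2,\quad c\eta=\ell=\kappa(1+q),\quad \frac{\xi\cos\vp}{z}=1+q,\\
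S^2=s^2+\kappa^2t^2,\qquad L=\frac{\sin2\alpha}{\sin2\theta}=\frac{S^2}\kappa=\kappa+\Sigma s^2 .
\end{gathered}
\end{equation}
In particular, $X/r^2$ is regular and positive.

The direction fields of the conformal Killing fields $(1-\lambda r^2)e_3+2\lambda zx$ satisfy $\nabla\vp=(\beta,\sigma)$. Profiles turn out to be close to them, and we measure the deviation by
\[
K=\beta-b=\beta p\,k,\qquad H=\sigma-N=\sigma q\,h .
\]
These formulas define $k$ and $h$. The function $K$ is odd in $\rho$, even in $z$, and vanishes for $z=0$. The function $H$ is even in $\rho$, odd in $z$, and vanishes for $\rho=0$. Hence $k$ and $h$ are regular. Finally, let
\[
y=pk,\qquad \delta=h-k,\qquad d=t^2k+s^2h,\qquad F=\Sigma-\Gamma d,\qquad A=L+pq\delta .
\]
From $\dot\vp=\xi b+\eta N$ and $\vp'=\xi N-\eta b$ we get
\begin{equation}\label{polar}
\dot\alpha=-stF,\qquad \alpha'=A,\qquad \dot\kappa=-\kappa F,\qquad \kappa'=\kappa\Gamma st\,\delta .
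\end{equation}
The boundary condition in \eqref{ELphi} says that $F=w$ on $\partial B$.

\subsection{Differential identities}
Differentiating the definitions, we find $\nabla\xi=(1+\eta b,\eta N)$ and
\[
\nabla\eta=(-\xi b,\,1-\xi N),\qquad
\nabla\sigma=(cb-\sigma^2,\,-cH),\qquad
\nabla\beta=\Bigl(-\frac{K\cos\vp}z,\ \beta^2+\frac{N\cos\vp}z\Bigr).
\]
Together with \eqref{trig}, this gives
\begin{equation}\label{table}
\begin{aligned}
r\nabla\log\sigma&=\bigl(L/t-\ell Xkt,\ -\ell Xhs\bigr), & r^2/\rho^2&=\eps p+\ell^2/s^2,\\
r\nabla\log\beta&=\bigl(-\ell Xkt,\ L/s-\ell Xhs\bigr), & r^2/z^2&=Xq+(1+q)^2/t^2,\\
r\nabla\log\eta&=\bigl(-X(1-y)t,\ (\ell+pqh)/s\bigr),\quad & r^2|\nabla u|^2&=Xq(1-y)^2+\eps p\bigl[1+(1-qh)^2\bigr].
\end{aligned}
\end{equation}

\smallskip
\noindent\emph{First-order identities.}
We have $\dv u=N+\sigma$, $\dv n=c-b$ and $[\partial_u,\partial_n]=-b\partial_u-N\partial_n$. The equation $\Delta\vp=\sigma c$ and the commutation rule applied to $\vp$ therefore read
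\begin{equation}\label{codazzi}
\partial_ub+\partial_nN=cH-\sigma b,\qquad \partial_nb-\partial_uN=b^2+N^2 .
\end{equation}
Substitute $b=\beta-\sigma\beta\xi k$ and $N=\sigma-\sigma\beta\eta h$, and divide by $\sigma\beta$. The result is
\begin{equation}\label{first}
\xi\partial_uk+\eta\partial_nh=P,\qquad \eta\partial_uh-\xi\partial_nk=st\,Q,
\end{equation}
where
\[
P=1-3(1+q)k-(4\ell+q)h+(2+3q)pk^2+(2\ell-p)qh^2,\qquad Q=\Gamma\delta\,(1+s^2h-t^2k).
\]
Since $r\partial_uf=t\dot f-sf'$ and $r\partial_nf=s\dot f+tf'$, the system \eqref{first} is equivalent to
\begin{equation}\label{oblique}
\dot h+\frac st\,h'=P+\dot\delta-s^2Q,\qquad \dot k-\frac ts\,k'=P-\dot\delta+t^2Q .
\end{equation}
On $\partial B$, formula \eqref{polar} gives $r\partial_r(\Gamma st\delta)=-F'=0$. Moreover $r\partial_r\log(\Gamma st)=2\ell F/\eps$. Therefore
\begin{equation}\label{deltadot}
\dot\delta=-2\delta\,\frac{\ell F}{\eps}=-2\delta\bigl[(1+q)(1-y)+\ell(1-qh)\bigr]\qquad\text{on }\partial B .
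\end{equation}

\smallskip
\noindent\emph{Second-order identities.}
Consider the operator
\[
\M=\Delta+2(N\partial_u-b\partial_n)+|\nabla u|^2=\Delta+2(\vp_\rho\partial_z-\vp_z\partial_\rho)+|\nabla u|^2 .
\]
From $\Delta\cos\vp=-|\nabla u|^2\cos\vp$, $\Delta\sin\vp=(\rho^{-2}-|\nabla u|^2)\sin\vp$ and the product rule,
\begin{equation}\label{M1}
\M\sigma=\frac{2H}{\rho^2},\qquad \M\beta=\frac\beta{\rho^2}+\frac{2K}{z^2},\qquad \M\eta=\frac\eta{\rho^2}-4b .
\end{equation}
Since $\curl u=b\,e_\psi$, the curl and the divergence of the harmonic map equation are
\[
(\Delta+|\nabla u|^2-\rho^{-2})\,b=\partial_n|\nabla u|^2,\qquad (\Delta+|\nabla u|^2)(N+\sigma)=-\partial_u|\nabla u|^2 .
\]
We use \eqref{codazzi} to eliminate $\partial_nN$ from the former and $\partial_ub$ from the latter. This yields
\begin{equation}\label{M2}
\M b=\frac b{\rho^2}-2b\sigma N-2cH^2,\qquad \M_1H=-2b^2\sigma,\qquad \M_2K=2b\sigma N+2cH^2,
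\end{equation}
where
\[
\M_1=\M-(2\sigma^2+2bc+4c^2),\qquad \M_2=\M-\rho^{-2}-2z^{-2}.
\]
Products are handled by the rule
\begin{equation}\label{product}
\frac{\M(f_1f_2f_3)}{f_1f_2f_3}=\sum_i\frac{\M f_i}{f_i}-2|\nabla u|^2+2\sum_{i<j}\nabla\log f_i\cdot\nabla\log f_j .
\end{equation}

Finally, differentiating \eqref{ELphi} in $\theta$ gives $\rho^2\Delta A=2\cos\vp\,(A\cos\vp-S)$. We subtract the Laplacian of $L=\cos2\vp-\sin2\vp\cot2\theta$ and use $\vp'=1-A$. Since $A-L=pq\delta$, we obtain
\begin{equation}\label{M3}
\begin{aligned}
\bigl[\Delta-2c^2-2(\rho^{-2}+z^{-2})\cos2\vp\bigr](pq\delta)&=4L\bigl(|\nabla\vp|^2-\beta^2-\sigma^2\bigr)\\
&=-\frac{4Lpq}{r^2}\bigl[Xk(2-y)+\eps h(2-qh)\bigr].
\end{aligned}
\end{equation}

\subsection{Pointwise bounds}
The bounds that we propagate in $w$ are
\begin{equation}\label{bounds}
0\leqslant h\leqslant\tfrac12,\qquad -\tfrac\kappa2\leqslant k\leqslant h,\qquad y\leqslant\tfrac27\qquad\text{on }\overline B .
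\end{equation}
They imply $|d|\leqslant\frac12$. Since $\kappa F=\eps(1+\kappa-\eps d)$, they also imply
\begin{equation}\label{conseq}
0\leqslant\delta\leqslant\frac{1+\kappa}2,\quad Q\geqslant0,\quad \kappa'\geqslant0,\quad F\geqslant2\eps,\quad \frac\eps2\leqslant\kappa F\leqslant2\eps,\quad A\geqslant L\geqslant S\geqslant\kappa .
\end{equation}

\begin{lemma}\label{lem:strict}
Let $0<w\leqslant7$. If a profile satisfies \eqref{bounds}, then all five inequalities in \eqref{bounds} are strict on $\overline B$, and $X\leqslant11r^2$.
\end{lemma}

\begin{proof}
We use two facts about a regular function $f\geqslant0$ that vanishes at a point $x_0$.
\begin{enumerate}[(a)]
\item Suppose that $\nabla f(x_0)=0$, which is automatic if $x_0\in B$. Let $i,j\geqslant0$ be integers and let $v$ be bounded. Then
\[
\rho^{-i}z^{-j}\bigl(\Delta-i^2\rho^{-2}-j(j-1)z^{-2}+v\bigr)(\rho^iz^jf)=f_{\rho\rho}+\frac{2i+1}\rho f_\rho+f_{zz}+\frac{2j}zf_z+vf
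\]
has a nonnegative limit at $x_0$, because the Hessian of $f$ is nonnegative there. The limit is unchanged if $\Delta$ is replaced by $\M$, because $\vp_z/\rho$ and $\vp_\rho/z$ are bounded.
\item If $x_0\in\partial B$, then $\dot f+\frac stf'\leqslant0$ and $\dot f-\frac tsf'\leqslant0$ at $x_0$. Indeed, $\dot f\leqslant0$ and $f'=0$ there. If $t=0$ in the first expression, or $s=0$ in the second, the tangential term has the limit $-f''/A\leqslant0$.
\end{enumerate}

\smallskip
\noindent\emph{Step 1. The axis and the boundary.}
On the axis, \eqref{first} reads $\dot k=1-3k-4\kappa h+2\eps k^2$. In particular $3k+4h=1$ at the origin, so $f=(3+4\kappa)k-1$ is nonpositive there. Using $h\geqslant k$ and $\dot\kappa=-\eps(1+\kappa-\eps k)$, we get
\[
\dot f\leqslant-(3+4\kappa-2\eps k)f-2\eps k(1+2\kappa-2\eps k).
\]
The right-hand side is negative where $f>0$. Hence $k\leqslant1/(3+4\kappa)$ on the axis.

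At the pole $x=e_3$ this gives $w=\Sigma-\Gamma k\geqslant\frac23X$. Thus $X<11$, $\kappa>\frac1{12}$ and $\eps d=\eps k<\frac{11}{40}$ at the pole. Since $X'\leqslant0$ and $\dot X=F/\kappa\geqslant2X$, we obtain $X\leqslant11r^2$ everywhere.

On $\partial B$ we have $\eps d=1+\kappa-w\kappa/(1-\kappa)$. The derivative of this expression in $\kappa$ is $1-w/\eps^2$, which is negative because $w=F\geqslant2\eps$. So $\eps d$ is nonincreasing in $\theta$. It equals $\eps h$ on the equator, and therefore
\begin{equation}\label{dbound}
0\leqslant(\eps h)|_{r=1,\,z=0}\leqslant\eps d<\tfrac{11}{40}<\tfrac27\qquad\text{on }\partial B .
\end{equation}

\smallskip
\noindent\emph{Step 2. $y<\frac27$.}
On $\partial B$ we have $y=pk\leqslant pd\leqslant\eps d<\frac27$. At an interior point where $y=\frac27$ we have $z\neq0$, and by \eqref{M1} and \eqref{M2},
\[
(\M-\rho^{-2})\bigl(b-\tfrac57\beta\bigr)=-2b\Bigl(\sigma N+\frac2{7z^2}\Bigr)-2cH^2 .
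\]
Here $\sigma N\geqslant-\frac12q\sigma^2=-\frac12\kappa p\beta^2\geqslant-1/(8z^2)$. Since $b-\frac57\beta=\beta(\frac27-y)$ and $b/\rho>0$, this contradicts (a) with $(i,j)=(1,0)$.

\smallskip
\noindent\emph{Step 3. $h>0$.}
An interior zero is excluded by $\M_1H=-2b^2\sigma$ and (a) with $(i,j)=(2,1)$. If $h$ vanishes at a point of $\partial B$, then $d\leqslant0$ there, and by \eqref{dbound} $h$ vanishes on the equator of $\partial B$. There $p=0$ and $q=X$, so \eqref{oblique} and \eqref{deltadot} give
\[
\dot h+\frac sth'=1-3(1+X)k+2(2+X)k+\Gamma k=1+\kappa k>0 .
\]
This contradicts (b).

\smallskip
\noindent\emph{Step 4. $k<h$.}
At a zero of $\delta$ the gradient of $\delta$ vanishes; on $\partial B$ this follows from \eqref{deltadot}. At such a point the last bracket in \eqref{M3} equals $h(2\Sigma-\Gamma h)\geqslant hX$. By Step~3, this contradicts (a) with $(i,j)=(2,2)$.

\smallskip
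\noindent\emph{Step 5. $h<\frac12$.}
At a point where $h=\frac12$, we insert \eqref{table}, \eqref{M1} and \eqref{M2} into \eqref{product}, and find
\begin{align*}
\frac{r^2\,\M_1(\sigma\beta\eta-2H)}{X\sigma\beta\eta}
={}&\ell\,(-4+3p+6y+2yk)-\tfrac12\kappa p\,(q-2)(q-4)\\
&+q\bigl(-3+12y-6y^2-3\ell+\tfrac32\ell^2+2\ell yk\bigr).
\end{align*}
We have $\frac12(q-2)(q-4)\geqslant1-q^2$ and $\kappa(1+q)=\ell$. Also $2yk\leqslant|y|\leqslant\frac12$, so that $6y+2yk\leqslant2$. Finally, $-3+12y-6y^2<0$ for $y\leqslant\frac27$. The right-hand side is therefore at most
\[
\ell(-2+2p)+q\ell\bigl(-\tfrac52+\tfrac32\ell+p\bigr)\leqslant-2\ell^2<0 .
\]
By (a) with $(i,j)=(2,1)$, the point must lie on $\partial B$. There \eqref{deltadot} gives
\[
P+\dot\delta=\ell(k-3)-2q\ell k+q\bigl(pk^2-\tfrac34p-1+\tfrac12\ell\bigr)<0,
\]
because $-2qk\leqslant\kappa q\leqslant1$. By \eqref{oblique}, this contradicts (b) for $f=\frac12-h$.

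\smallskip
\noindent\emph{Step 6. $k>-\frac\kappa2$.}
Note that $\sigma^2\eta+2K=\beta p(\kappa+2k)$. The same substitution as in Step~5 gives
\begin{align*}
\frac{r^2\,\M_2(\sigma^2\eta+2K)}{X\sigma^2\eta}
={}&-4L(1-y+\ell k)-q(2-6\ell^2h^2)+(1+q)\,y\,(4-4y+2\ell k)\\
&-4qh(1-y-\kappa p)-2q(1-y)^2-2\kappa p\bigl[1+(1-qh)^2\bigr]-2\kappa(L+1+q).
\end{align*}
At a point where $k=-\frac\kappa2$ we have $y\leqslant0$. The first term is then at most $-2L$, and all the others are nonpositive. By (a) with $(i,j)=(1,2)$, the point must lie on $\partial B$. There $k\leqslant0$ and \eqref{deltadot} give
\[
P-\dot\delta\geqslant1-(4\ell+q)h+(2\ell-p)qh^2+2h(1+q+\ell-\ell qh)=1+2ph+qh(1-ph)\geqslant1 ,
\]
and $Q\geqslant\Gamma\delta$. For $f=k+\frac\kappa2$, we deduce from \eqref{oblique} and \eqref{polar} that
\[
\dot f-\frac tsf'=P-\dot\delta+t^2Q-\frac\kappa2\bigl(F+\Gamma t^2\delta\bigr)\geqslant1-\eps>0 .
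\]
This contradicts (b).
\end{proof}

\subsection{Continuation in the anchoring strength}

\begin{proposition}\label{prop:branch}
There is a family of profiles $\vp^w$, $0<w\leqslant7$, which satisfy \eqref{bounds}, depend continuously on $w$ in $C^\infty$, and tend to $0$ as $w\to0$.
\end{proposition}

\begin{proof}
We regard $\tau$ as an $O(4)\times O(3)$-invariant function on the unit ball of $\RR^4\times\RR^3$, with $\rho$ and $z$ the norms of the two components. Then \eqref{ELphi} becomes
\begin{equation}\label{seven}
\Delta_{\RR^7}\tau=\frac{\sin\vp\cos\vp-\vp}{\rho^3z},\qquad
\partial_r\tau+2\tau=w\Bigl(\cos2\vp+(\rho^2-z^2)\frac{\sin2\vp}{2\rho z}\Bigr)\ \text{ for }r=1 .
\end{equation}
Both right-hand sides are entire functions of $(\rho^2,z^2,\tau)$. In H\"older spaces of invariant functions, the linearized problem is a compact perturbation of the invertible Robin problem on the left. It is therefore Fredholm of index zero.

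\smallskip
\noindent\emph{Step 1. Small $w$.}
The implicit function theorem at $(w,\tau)=(0,0)$ gives smooth solutions with
\[
\tau=\frac w2+\frac{w^2}{28}(1+3\rho^2-4z^2)+O(w^3)
\]
in every $C^j$ norm. For small $w>0$ they are profiles. Both $K/(\rho z^2)$ and $H/(\rho^2z)$ equal $w^2/28+O(w^3)$, so $h$ and $k$ equal $\frac17+O(w)$.

It remains to check that $\delta\geqslant0$. Regard $f=pq\delta/(\rho z)^2$ as a function on the unit ball of $\RR^6\times\RR^5$. By \eqref{M3} and \eqref{deltadot},
\[
\Delta_{\RR^{11}}f+(6\sigma^2+4\beta^2)f\leqslant0,\qquad \partial_rf+(4+w\cos2\alpha)f=0\ \text{ for }r=1 .
\]
We test with the negative part of $f$. Since $6\sigma^2+4\beta^2=O(w^2)$, the Poincar\'e inequality with a boundary term (see, e.g., \cite[Lemma~1]{DMS}) gives $f\geqslant0$ for small $w$.

\smallskip
\noindent\emph{Step 2. Nondegeneracy.}
At a profile, an element of the kernel corresponds to a function $v$ such that $v/(\rho z)$ is regular and
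\[
\Delta v=\rho^{-2}\cos2\vp\;v\ \text{ in }B,\qquad \partial_rv=-w\cos2\alpha\;v\ \text{ on }\partial B .
\]
The function $T=st$ satisfies the same boundary condition, and
\[
\Delta T-\rho^{-2}\cos2\vp\;T=-\bigl(4|\nabla\alpha|^2+2\kappa/r^2\bigr)T .
\]
The quotient $f=v/T$ is $r^2$ times a regular function. It solves $\dv(T^2\nabla f)=(4|\nabla\alpha|^2+2\kappa/r^2)T^2f$, with $\partial_rf=0$ on $\partial B$. Testing with $f$ gives $f=0$. The implicit function theorem thus applies at every profile. By Lemma~\ref{lem:strict}, if $w\leqslant7$ and the profile satisfies \eqref{bounds}, so do the nearby solutions.

\smallskip
\noindent\emph{Step 3. Compactness.}
Consider profiles satisfying \eqref{bounds} with parameters $w_j\to\bar w\in(0,7]$. By Lemma~\ref{lem:strict}, $\sin\vp/(\rho z)=XS/r^2\leqslant11$, so the functions $\tau_j$ are uniformly bounded. Elliptic estimates for \eqref{seven} give a subsequence that converges in $C^\infty$.

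The limit satisfies $0\leqslant\vp\leqslant\theta$ in the quadrant, and $S\geqslant\frac1{12}$. The limit $\tau$ is nonnegative and superharmonic, so it attains its minimum on the boundary. If the minimum were zero, then \eqref{seven} would give $\partial_r\tau=\bar w>0$ at a minimum point, which is impossible. The limit is therefore a profile, and it satisfies \eqref{bounds}.

By Steps 2 and 3, the branch of Step 1 continues up to and including $w=7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axial}]
Assertion i) follows from Proposition~\ref{prop:branch}. The map $U(x,a)=u^w_a(x)$ is smooth on $\overline B\times\Stwo$. An infinitesimal rotation $\Omega$ changes $u$ by $\Omega u-(\Omega x)\cdot\nabla u$. Hence, at $a=e_3$,
\begin{equation}\label{daU}
\dd_aU(e_\rho)=(1-\vp')\,n=A\,n,\qquad \dd_aU(e_\psi)=(\cos\vp-z\sigma)\,e_\psi=S\,e_\psi .
\end{equation}
We have $A\geqslant S>0$ on $\overline B$. By rotation invariance, $U(x,\cdot)$ is a local diffeomorphism of $\Stwo$ for every $x$. Since $\Stwo$ is compact and simply connected, it is a diffeomorphism.
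\end{proof}

\section{An identity for the excess energy}\label{sec:identity}

Fix $w\in(0,7]$, and write $u=u^w$ and $U(x,a)=u_a(x)$. Every $\m\in H^1(B,\Stwo)$ is of the form
\[
\m(x)=U(x,a(x))
\]
for a unique $a\in H^1(B,\Stwo)$. Axial states correspond to constant $a$. The hedgehogs correspond to $a=\pm\hat x$, because $u=e_3$ on the axis. As in \cite{BCL}, we let
\[
D=\bigl(a\cdot\partial_2a\times\partial_3a,\ a\cdot\partial_3a\times\partial_1a,\ a\cdot\partial_1a\times\partial_2a\bigr).
\]
From now on, a function of $(r,\theta)$ is also regarded as a function of $(x,a)$, with $\theta$ the angle between $x$ and $a$. The vectors $e_\rho$, $e_\psi$ and $e_\theta$ are taken relative to the axis $a$ as well. By \eqref{daU},
\begin{equation}\label{AMGM}
|\dd_aU\,\nabla a|^2=A^2|e_\rho\cdot\nabla a|^2+S^2|e_\psi\cdot\nabla a|^2\geqslant2AS\,|D| .
\end{equation}
We define
\begin{equation}\label{Y}
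Y(r,\theta)=\int_\theta^{\pi/2}\frac{A^2+S^2-2AS\cos\vp}{\sin\theta}\,\dd\theta .
\end{equation}
The numerator is regular and vanishes on the axis. Thus $Y$ is bounded, smooth for $x\neq0$, and odd in $a$.

\begin{proposition}\label{prop:identity}
Let $\chi$ be a smooth function on $(\overline B\setminus\{0\})\times\Stwo$ which is odd in $a$ and vanishes for $x\in\partial B$. Assume that $V=Y\hat x+\nabla_x\chi$ is bounded. Then, for every $\m\in H^1(B,\Stwo)$,
\begin{equation}\label{identity}
\E_w(\m)-\E_w(u)=\int_B|\dd_aU\,\nabla a|^2-2\,V(x,a(x))\cdot D .
\end{equation}
\end{proposition}

\begin{proof}
Repeated indices are summed. Set $e=|\nabla_xU|^2$ and $W=w|U\times x|^2$. For each $x$, consider the one-forms $\Theta_i=\partial_{x_i}U\cdot\dd_aU$ on $\Stwo$. By the chain rule,
\begin{equation}\label{chain}
|\nabla\m|^2=e+2\Theta_i(\partial_ia)+|\dd_aU\,\nabla a|^2 .
\end{equation}
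Every $u_a$ solves \eqref{EL}. Hence
\begin{equation}\label{noether}
2\,\partial_{x_i}\Theta_i=\dd_ae\ \text{ in }B,\qquad 2\,x_i\Theta_i=-\dd_aW\ \text{ on }\partial B .
\end{equation}

\smallskip
\noindent\emph{Step 1. The differential of $\Theta_i$.}
Let $J_i$ be the density of $\dd_a\Theta_i$ with respect to the area form. At $a=e_3$ we have $J=U_2\cdot\nabla U_1-U_1\cdot\nabla U_2$, where by \eqref{daU}
\[
U_1=\dd_aU(e_1)=A\cos\psi\,n-S\sin\psi\,e_\psi,\qquad U_2=\dd_aU(e_2)=A\sin\psi\,n+S\cos\psi\,e_\psi .
\]
The meridian components of $J$ cancel. Using $\partial_\psi n=\cos\vp\,e_\psi$, we find
\[
J=-\frac{A^2+S^2-2AS\cos\vp}{\rho}\,e_\psi=\frac{Y'}{r}\,e_\psi=-\curl_xV .
\]
By rotation invariance, this holds for every $a$.

\smallskip
\noindent\emph{Step 2. Decomposition on $\Stwo$.}
For a function $v$ of zero mean on $\Stwo$, let $\Lambda v=*\,\dd\,\Delta_{\Stwo}^{-1}v$. The differential of this one-form has density $v$, and $\Lambda$ is bounded on $L^\infty$. Since $V$ is odd in $a$, the forms $\gamma_i=\Lambda V_i$ are well defined. They are bounded, smooth for $x\neq0$, and satisfy $\curl_x\gamma=-\Lambda J$.

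The forms $\Theta_i-\Lambda J_i$ are closed. Consequently
\[
\Theta_i=\dd_af_i-(\curl_x\gamma)_i
\]
for smooth functions $f_i$ on $\overline B\times\Stwo$ of zero mean in $a$. By \eqref{noether}, $\dv_xJ=0$ in $B$ and $x\cdot J=0$ on $\partial B$. Denoting the mean in $a$ by a bar, we then get from \eqref{noether}
\[
2\dv_xf=e-\bar e\ \text{ in }B,\qquad 2\,x\cdot f=\overline W-W\ \text{ on }\partial B .
\]
We apply the divergence theorem to the $H^1$ field $f(x,a(x))$ and obtain
\begin{equation}\label{linearpart}
\int_B\bigl(e+2\Theta_i(\partial_ia)\bigr)+\int_{\partial B}W=\int_B\bar e+\int_{\partial B}\overline W-2\int_B(\curl_x\gamma)_i(\partial_ia).
\end{equation}
The first two terms on the right add up to the mean of $\E_w(u_a)$ over $a\in\Stwo$, which is $\E_w(u)$.

\smallskip
\noindent\emph{Step 3. The last term.}
We extend the $\gamma_i$ to one-forms on $\RR^3$, by pulling back under the radial projection and multiplying by a cutoff equal to $1$ near $\Stwo$. For a smooth map $a:\overline B\to\RR^3$, set $\Xi_j=\epsilon_{jil}\,\gamma_l(\partial_ia)$. Then, for $x\neq0$,
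\[
\dv\Xi=-(\curl_x\gamma)_i(\partial_ia)+\tfrac12\epsilon_{jil}\,\dd_a\gamma_l(\partial_ja,\partial_ia).
\]
On $\partial B$ the vector $V$ is parallel to $x$, hence so is $\gamma$, and $\Xi\cdot x=0$.

Multiply by a cutoff in $x$ that vanishes for $r<r_0$ and equals $1$ for $r>2r_0$, and integrate by parts. The resulting identity is at most quadratic in $\nabla a$, with bounded continuous coefficients. It therefore extends to all $a\in H^1(B,\RR^3)$. Since $|\Xi|\leqslant C|\nabla a|$, the term containing the gradient of the cutoff tends to zero as $r_0\to0$. For $\Stwo$-valued $a$ we are left with
\[
\int_B(\curl_x\gamma)_i(\partial_ia)=\int_BV\cdot D .
\]
Together with \eqref{chain} and \eqref{linearpart}, this proves \eqref{identity}.
\end{proof}

We use the subscript $0$ for values at $\theta=0$, and the subscript $\mathrm e$ for values at $\theta=\pi/2$. Let
\[
I(r)=\int_0^r\kappa_0^2,\qquad M(r)=\int_0^rY_0,\qquad \lambda=\frac{M(1)}{I(1)} .
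\]
Apply \eqref{identity} with $\chi=0$ to $a=\hat x$. Since $A_0=S_0=\kappa_0$ and $D=\hat x/r^2$, we get
\begin{equation}\label{gap}
8\pi-\E_w(u)=8\pi\bigl(I(1)-M(1)\bigr)=8\pi I(1)\,(1-\lambda).
\end{equation}

\section{Construction of the calibration}\label{sec:calibration}

By \eqref{AMGM} and \eqref{identity}, the map $u$ is a minimizer if $\chi$ can be chosen so that $|V|\leqslant AS$. By \eqref{gap}, this requires $\lambda\leqslant1$. We now show that this necessary condition is sufficient.

\begin{proposition}\label{prop:calibration}
Assume that $\lambda\leqslant1$. There is a function $\chi$ as in Proposition~\ref{prop:identity} such that
\[
|V|<AS\ \text{ if }a\neq\pm\hat x,\qquad |V|=\lambda AS\ \text{ if }a=\pm\hat x ,
\]
and $|V|/(AS)\to\lambda$ uniformly in $a$ as $x\to0$. Moreover, $\int_0^1X_{\mathrm e}\,\dd r\leqslant1$.
\end{proposition}

\subsection{Estimates on concentric spheres}
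By symmetry it suffices to consider $0\leqslant\theta\leqslant\pi/2$. Since $\alpha'=A>0$, we can use $(r,t)\in(0,1]\times[0,1]$ as coordinates. The equator is $t=0$ and the axis is $t=1$. Integrals in $t$ are taken at fixed $r$, where $\dd t=-sA\,\dd\theta$. From \eqref{trig} and \eqref{polar},
\begin{equation}\label{tder}
\partial_t\log\kappa=-\frac{\Gamma t\delta}A,\qquad
\partial_t\log S=-\frac{t(\Sigma+\Gamma t^2\delta)}A,\qquad
r\partial_r\big|_t\log\kappa=-\frac{FL}A .
\end{equation}
We set
\[
G=\int_\theta^{\pi/2}ASs\,\dd\theta=\int_0^tS\,\dd t,\qquad g=\frac{A^2+S^2-2AS\cos\vp}{s^2A},
\]
so that $Y=\int_0^tgS\,\dd t$. Like $Y$, the function $G$ is smooth for $x\neq0$ and odd in $a$.

\begin{lemma}\label{lem:spheres}
The following assertions hold.
\begin{enumerate}[i)]
\item The functions $\kappa$ and $S$ are nonincreasing in $t$. Moreover $G_0\geqslant\max\{\pi/4,\kappa_0\}$ and $X_{\mathrm e}\geqslant\eps_0$.
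\item $\Gamma\leqslant g\leqslant(1+\frac23t^2)\,\Gamma$.
\item $t\int_t^1gS\,\dd t\leqslant\frac9{16}\,\eps_0LS$.
\item The function $M(r)/r$ is nondecreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Monotonicity follows from \eqref{tder}, and the bound on $G_0$ from $S\geqslant\max\{s,\kappa_0\}$. Since $\delta\leqslant1$ and $A\geqslant L=s^2/\kappa+\kappa t^2\geqslant2st$, we have $\partial_t(1/\eps)=-t\delta/A\geqslant-1/(2s)$. Integration gives
\[
\frac1{X_{\mathrm e}}=\frac1{\eps_{\mathrm e}}-1\leqslant\frac1{\eps_0}+\frac\pi4-1<\frac1{\eps_0}.
\]

ii) Let $\nu=p\delta$, so that $0\leqslant\nu\leqslant\frac12(1-\kappa^2)t^2$. We have $S\cos\vp=\ell$, $S\sin\vp=\eps st$ and $A-\ell=q(1+\nu)$. Hence
\[
\frac g\Gamma=\frac{L+(s^2/\kappa)(2\nu+\nu^2)}{A},\qquad A=L+(s^2/\kappa)\,\eps\nu .
\]
Since $s^2/\kappa\leqslant L$, it follows that
\[
1\leqslant\frac g\Gamma\leqslant\frac{(1+\nu)^2}{1+\eps\nu}\leqslant1+(1+\kappa)\nu+\kappa^2\nu^2 .
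\]
On $[0,1]$ we have $\frac12(1+\kappa)(1-\kappa^2)\leqslant\frac{16}{27}$ and $\frac14\kappa^2(1-\kappa^2)^2\leqslant\frac1{27}$. This proves ii).

iii) By \eqref{tder}, $LS=S^3/\kappa$ and $\eps\delta\leqslant\frac12$,
\[
-\partial_t(LS)=\frac{LSXt}A\bigl[3(1+\kappa)+3\nu-\eps\delta\bigr]\geqslant\frac{LSXt}A\Bigl(\frac52+3\nu\Bigr).
\]
The formula for $g$ gives $tgS\leqslant\frac{LSXt}A\,\eps(1+\nu)^2$. For $0\leqslant\nu\leqslant\frac12$ we have $(1+\nu)^2\leqslant\frac9{16}(\frac52+3\nu)$. So $tgS\leqslant-\frac9{16}\eps_0\,\partial_t(LS)$, and iii) follows by integrating over $(t,1)$.

iv) We have $\Gamma S=\eps^2\sqrt{s^2/\kappa^2+t^2}$. At fixed $t$, the square root is nondecreasing in $r$. Since $A\leqslant\frac32L$ and $\kappa F\geqslant\eps/2$,
\[
r\partial_r\big|_t\log\eps^2=\frac{2\kappa F}{\eps}\,\frac LA\geqslant\frac23 .
\]
By ii), it follows that $Y_0(r_1)\leqslant\frac53(r_1/r)^{2/3}Y_0(r)$ for $r_1\leqslant r$. Integrating in $r_1$ gives $M(r)\leqslant rY_0(r)$.
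\end{proof}

\subsection{Proof of Proposition~\ref{prop:calibration}}
We take
\[
\chi=r\mu(r)\,G,\qquad \mu=\frac{\lambda I-M}{rG_0}.
\]
This function is smooth for $x\neq0$, odd in $a$, and zero on $\partial B$. Since $\kappa_0$ decreases with $r$, so does $I/r$. By Lemma~\ref{lem:spheres}\,iv), the function $(\lambda I-M)/r$ is nonincreasing. It vanishes at $r=1$, so $\mu\geqslant0$.

\smallskip
\noindent\emph{Step 1. Formulas for $V$.}
We have
\[
V=V_r\,\hat x-\mu ASs\,e_\theta,\qquad V_r=Y+(r\mu)_r\,G+\mu\dot G .
\]
On the axis $\chi=\lambda I-M$, so $V_r=\lambda\kappa_0^2=\lambda AS$ there.

By \eqref{polar}, $\dot t=s^2tF$. By \eqref{tder}, $r\partial_r|_tS=-\zeta S$ with $\zeta=\kappa t^2F/A\geqslant0$. Therefore
\begin{equation}\label{V1}
V_r=\mu Ss^2tF+\int_0^t\bigl(g-\mu\zeta+(r\mu)_r\bigr)S\,\dd t .
\end{equation}
Next, $s^2F=A-\Gamma s^2h-\kappa$, and \eqref{tder} gives
\[
\partial_t(\kappa St)+\zeta S=\kappa S\Bigl(1-\frac{\Gamma t^2(h+\delta)}A\Bigr).
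\]
So \eqref{V1} can also be written as
\begin{equation}\label{V2}
V_r=\mu St\,(A-\Gamma s^2h)+\int_0^t\bigl(Z+(r\mu)_r\bigr)S\,\dd t,\qquad Z=g-\mu\kappa+\frac{\mu\kappa\Gamma t^2(h+\delta)}A .
\end{equation}

Let $\langle\cdot\rangle$, $\langle\cdot\rangle_-$ and $\langle\cdot\rangle_+$ be the averages with respect to $S\,\dd t$ over $(0,1)$, $(0,t)$ and $(t,1)$. Let $\omega=G/G_0\in[0,1]$. Evaluating \eqref{V2} at $t=1$ gives
\begin{equation}\label{ODE}
(r\mu)_r=(\lambda-\mu)\frac{\kappa_0^2}{G_0}-\langle Z\rangle .
\end{equation}
Substituting this back into \eqref{V2}, we obtain
\begin{equation}\label{V3}
V_r=\mu St\,(A-\Gamma s^2h)+(\lambda-\mu)\kappa_0^2\,\omega+\omega\,(G_0-G)\bigl(\langle Z\rangle_--\langle Z\rangle_+\bigr).
\end{equation}
As $r\to0$ we have $\kappa,A,S\to1$, $\mu\to\lambda$ and $Z\to-\lambda$, uniformly in $t$. Hence $V_r\to\lambda t$ and $|V|/(AS)\to\lambda$.

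\smallskip
\noindent\emph{Step 2. An upper bound for $\mu$.}
We have $Z\geqslant\Gamma-\mu\kappa$, $\lambda\leqslant1$ and $1+\Gamma-\kappa=X$. So \eqref{ODE} gives
\[
\bigl(r(1-\mu)\bigr)_r\geqslant\langle X\rangle+\Bigl(\langle\kappa\rangle-\frac{\kappa_0^2}{G_0}\Bigr)(1-\mu).
\]
The coefficient in parentheses is $O(r^2)$, and it is nonnegative by Lemma~\ref{lem:spheres}\,i). Since $r(1-\mu)\to0$ as $r\to0$, Gronwall's lemma gives $\mu\leqslant1$. Consequently
\[
r\bigl(1-\mu(r)\bigr)\geqslant\int_0^rX_{\mathrm e}\geqslant\int_0^r\eps_0 .
\]
At $r=1$ this proves $\int_0^1X_{\mathrm e}\leqslant1$. Since $\dot\eps=\kappa F\leqslant2\eps$, we have $\eps_0(r_1)\geqslant(r_1/r)^2\eps_0(r)$ for $r_1\leqslant r$. We conclude that
\begin{equation}\label{mu}
0\leqslant\mu\leqslant1-\tfrac13\eps_0 .
\end{equation}

\smallskip
\noindent\emph{Step 3. The case $V_r\geqslant0$.}
By Lemma~\ref{lem:spheres}\,ii), $\kappa\leqslant A$ and $h+\delta\leqslant1+\frac\kappa2$,
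\[
0\leqslant Z-(\Gamma-\mu\kappa)\leqslant\Bigl(\frac53+\frac\kappa2\Bigr)\Gamma t^2\leqslant\frac53\,\eps\Sigma\,t^2 .
\]
The functions $\Gamma-\mu\kappa$ and $\eps\Sigma$ are nondecreasing in $t$. Since $S$ is nonincreasing, $\langle t^2\rangle_-\leqslant t^2/3$. Hence $\langle Z\rangle_--\langle Z\rangle_+\leqslant\frac59\eps\Sigma t^2$.

We also have $G_0-G\leqslant S(1-t)$ and $t^2(1-t)\leqslant s^2/2$, and $\eps\leqslant3(1-\mu)$ by \eqref{mu}. The last term of \eqref{V3} is therefore at most $\frac56(1-\mu)S\Sigma s^2$. The middle term is at most $(1-\mu)S\kappa$. For $s>0$ we get
\[
V_r\leqslant\mu ASt+(1-\mu)S\bigl(\kappa+\tfrac56\Sigma s^2\bigr)<AS\,(\mu t+1-\mu),
\]
because $A\geqslant L=\kappa+\Sigma s^2$. If $V_r\geqslant0$ and $s>0$, it follows that
\[
\frac{|V|^2}{A^2S^2}<(\mu t+1-\mu)^2+\mu^2s^2=1-2\mu(1-\mu)(1-t)\leqslant1 .
\]

\smallskip
\noindent\emph{Step 4. The case $V_r<0$.}
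We now eliminate $(r\mu)_r$ from \eqref{V1}, using again the value at $t=1$:
\begin{align*}
V_r&=\mu Ss^2tF+\lambda\kappa_0^2\,\omega+(1-\omega)\int_0^t(g-\mu\zeta)S\,\dd t-\omega\int_t^1(g-\mu\zeta)S\,\dd t\\
&\geqslant\mu\Bigl(Ss^2tF-(1-\omega)\int_0^t\zeta S\,\dd t\Bigr)-\omega\int_t^1gS\,\dd t .
\end{align*}
By \eqref{conseq}, $\zeta S\leqslant2\eps t^2$, so $\int_0^t\zeta S\,\dd t\leqslant\frac23\eps t$. Also $1-\omega\leqslant\frac4\pi Ss^2$. Since $F\geqslant2\eps$, the expression in parentheses is nonnegative. Now $\omega\leqslant4t/\pi$, and Lemma~\ref{lem:spheres}\,iii) gives
\[
V_r\geqslant-\frac9{4\pi}\,\eps_0AS .
\]
If $V_r<0$, then by \eqref{mu} and $0<\eps_0<1$,
\[
\frac{|V|^2}{A^2S^2}\leqslant\frac{81}{16\pi^2}\,\eps_0^2+\Bigl(1-\frac{\eps_0}3\Bigr)^2\leqslant1-\Bigl(\frac59-\frac{81}{16\pi^2}\Bigr)\eps_0<1 .
\]
In particular $V$ is bounded, and the proposition is proved. \qed

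\section{Classification of minimizers: Proof of Theorems~\ref{thm:main} and~\ref{thm:ineq}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. The threshold.}
We claim that $\E_7(u^7)>8\pi$. On the equatorial plane, $F=\Sigma-\Gamma h\leqslant\Sigma$. The function $v=(1-\kappa_{\mathrm e})/(1+\kappa_{\mathrm e})$ therefore satisfies $\dot v\leqslant2v$, so that $v(r)\geqslant v(1)r^2$. At $r=1$ we have $7=F\leqslant\Sigma=4v/(1-v^2)$, which forces $v(1)>\frac34$. Since $X_{\mathrm e}=2v/(1-v)$,
\[
\int_0^1X_{\mathrm e}\,\dd r\geqslant\int_0^1\frac{6r^2}{4-3r^2}\,\dd r=\frac4{\sqrt3}\log(2+\sqrt3)-2>1 .
\]
By Proposition~\ref{prop:calibration} we must have $\lambda>1$, and the claim follows from \eqref{gap}.

The function $w\mapsto\E_w(u^w)$ is continuous and tends to $0$ as $w\to0$. Let $w_*\in(0,7)$ be the first point at which it equals $8\pi$. By \eqref{gap}, $\lambda<1$ for $w<w_*$, and $\lambda=1$ for $w=w_*$.

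\smallskip
\noindent\emph{Step 2. The case $w<w_*$.}
For $w\leqslant w_*$, Propositions~\ref{prop:identity} and~\ref{prop:calibration} and \eqref{AMGM} give
\begin{equation}\label{final}
\E_w(\m)-\E_w(u^w)\geqslant\int_B\Bigl(1-\frac{|V|}{AS}\Bigr)|\dd_aU\,\nabla a|^2\geqslant0 .
\end{equation}
So the axial states are minimizers. If $w<w_*$, the weight in \eqref{final} is positive everywhere, and equality forces $a$ to be constant.

\smallskip
\noindent\emph{Step 3. The case $w=w_*$.}
The minimum is $8\pi$, so the hedgehogs are minimizers too. Let $\m$ be any minimizer. By \eqref{final}, $\nabla a=0$ a.e.\ on $\{a\neq\pm\hat x\}$. On $\{a=\pm\hat x\}$ we have $\nabla a=\pm\nabla\hat x$ a.e. Hence $\partial_ra=0$ and $|\nabla a|\leqslant\sqrt2/r$ a.e.\ in $B$. This means that $a(x)=\tilde a(\hat x)$ for a Lipschitz map $\tilde a:\Stwo\to\Stwo$.

If the open set $\{\hat x\in\Stwo:\tilde a(\hat x)\neq\pm\hat x\}$ is empty, then $\tilde a=\mathrm{id}$ or $\tilde a=-\mathrm{id}$, and $\m$ is a hedgehog. Otherwise $\tilde a$ equals a constant $a_0$ on a component of this set. The boundary of that component is contained in $\{\pm a_0\}$. Since $\Stwo\setminus\{\pm a_0\}$ is connected, $\tilde a\equiv a_0$, and $\m$ is an axial state.

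In particular, constant maps are not minimizers at $w_*$. Thus $8\pi w_*/3>8\pi$, that is, $w_*>3$.

\smallskip
\noindent\emph{Step 4. The case $w>w_*$.}
For every $\m$,
\[
\E_w(\m)=\E_{w_*}(\m)+(w-w_*)\int_{\partial B}|\m\times x|^2\geqslant8\pi .
\]
Equality holds exactly when $\m$ minimizes $\E_{w_*}$ and is normal on $\partial B$. An axial state is smooth and tangent to $\partial B$ along a great circle, so only the hedgehogs remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Assertion i) holds because $\min\E_{w_*}=8\pi$, while $\E_w(u^w)<8\pi$ for $w<w_*$.

For ii), let $w<w_*$. The ratio $|V|/(AS)$ is continuous and less than $1$ for $x\neq0$, and it tends uniformly to $\lambda<1$ as $x\to0$. Its supremum is therefore less than $1$. Since $A\geqslant S\geqslant\frac1{12}$, inequality \eqref{final} gives
\[
\|\nabla a\|_{L^2}^2\leqslant C\bigl(\E_w(\m)-\min\E_w\bigr).
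\]
Let $a_0\in\Stwo$ be a point nearest to the mean of $a$. The Poincar\'e inequality and $|a|=1$ give $\|a-a_0\|_{H^1}\leqslant C\|\nabla a\|_{L^2}$. Finally, $\|\m-u^w_{a_0}\|_{H^1}\leqslant C\|a-a_0\|_{H^1}$, because $U$ is smooth.
\end{proof}

\begin{remark}
The first-order character of the transition is also visible in the ground state energy. This energy is a concave function of $w$, and it equals $8\pi$ for $w\geqslant w_*$. Testing with $u^{w_*}$ shows that its left derivative at $w_*$ is at least $\int_{\partial B}|u^{w_*}\times x|^2>0$.
\end{remark}

\end{document}
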